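\documentclass[11pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb,amscd,amsthm}

\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Heis}{\mathcal H}
\newcommand{\Isom}{\operatorname{Isom}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\dv}{\operatorname{div}}

\begin{document}
\title[Exotic quasiconformal groups]{Exotic quasiconformal groups on the boundary of complex hyperbolic space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the Gehring--Palka problem has a negative answer on the boundary of complex hyperbolic $n$-space, for every $n\ge2$. There are discrete groups of real-analytic contactomorphisms, with dilatation uniformly as close to one as we wish, that are not isomorphic to any group of isometries. They act on the space itself changing distances by an arbitrarily small additive error. We also give a discrete torsion-free group that is uniformly quasiconformal but not quasiconformally conjugate to a conformal group. As a corollary we complete the list of irreducible symmetric spaces on which every quasi-action is quasi-conjugate to an isometric action.
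\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $B\subset\C^n$ $(n\ge2)$ be the unit ball with its complex hyperbolic distance $d$, and let $S=\partial B$ carry its standard sub-Riemannian structure. The conformal maps of $S$ are the boundary values of the elements of $\Isom(B,d)$. A group of homeomorphisms of $S$ is \emph{uniformly quasiconformal} if its elements are all $K$-quasiconformal for one $K$. Conjugating a conformal group by a quasiconformal map produces such a group, and one may ask whether there are any others.

For the round sphere this is the question of Gehring and Palka \cite{GP}. There are no others in dimension two, by Sullivan \cite{Sul} and Tukia \cite{Tuk80}. In higher dimensions Tukia \cite{Tuk81} found counterexamples, and discrete ones were given by Martin \cite{Martin}, Freedman and Skora \cite{FS}, and Isachenko \cite{Isa}. On $S$, Chow \cite{Chow} proved that a uniformly quasiconformal group is conjugate to a conformal one if it acts cocompactly on triples of distinct points. A hypothesis of this kind is kept in the later rigidity theorems for quasi-actions on complex hyperbolic space \cite{KL09} and for Carnot groups \cite{DFX}. To our knowledge it has not been decided, for any $n$, whether it can be dropped. The case $n=2$ is the least predictable, since the horizontal planes are then two-dimensional, as on the Riemann sphere.

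We prove that the hypothesis cannot be dropped in any dimension, even for real-analytic maps that are nearly isometric. Consider the group
$$\Lambda=\big\langle a_1,b_1,a_2,b_2,c\ \big|\ c\text{ is central},\ [a_1,b_1][a_2,b_2]=c\big\rangle .$$

\begin{theorem}\label{main}
For each $n\ge2$ there are $s_0,C>0$ and actions $\rho_s$, $|s|<s_0$, of $\Lambda$ on $\overline B$ by real-analytic diffeomorphisms, with the following properties.
\begin{enumerate}
\item[(i)] For all $g\in\Lambda$ and $x,y\in B$,
$$|d(\rho_s(g)x,\rho_s(g)y)-d(x,y)|\le C\sqrt{|s|}.$$
\item[(ii)] Every $\rho_s(g)$ restricts to a $(1+C|s|)$-quasiconformal contactomorphism of $S$.
\item[(iii)] If $s\ne0$, no homeomorphism of $S$ conjugates $\rho_s$ to a conformal action.
\item[(iv)] If $s=1/N$ with $N$ a positive integer, the action on $S$ has kernel $\langle c^N\rangle$. The word hyperbolic group $\Gamma_N=\Lambda/\langle c^N\rangle$ acts properly discontinuously and cocompactly on the complement of a circle in $S$, and it is not isomorphic to any subgroup of $\Isom(B,d)$.
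\end{enumerate}
\end{theorem}

The actions come from a Lie group. Write points of $B$ as $p=(z,w)$ and $q=(z',w')$, with $z,z'\in\C^{n-1}$. An element $g\in SU(n-1,1)$ acts isometrically by $(z,w)\mapsto(gz,w/j(g,z))$, where $j(g,z)$ is the denominator of the linear fractional map $z\mapsto gz$. Given a continuous branch $\tau$ of $\arg j(g,\cdot)$, we add a rotation:
\begin{equation}\label{twist}
T_s(g,\tau)(z,w)=\Big(gz,\ \frac{e^{-is\tau(z)}\,w}{j(g,z)}\Big).
\end{equation}
Up to a radial change of the variable $w$, these are the automorphisms of the Thullen domain $\{|z|^2+|w|^{2/(1+s)}<1\}$, see \cite{Thu}. They do not preserve the contact structure of $S$ in general. To control them we use the kernel
\begin{equation}\label{kernel}
E_s(p,q)=\zeta-e^{-is\arg\zeta}\,w\overline{w'},\qquad \zeta=1-\langle z,z'\rangle,\quad |\arg\zeta|<\frac\pi2 .
\end{equation}
For $s=0$ it is the kernel $1-\langle p,q\rangle$, which determines both $d$ and the visual metric on $S$.

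The proof of Theorem~\ref{main} rests on two facts about $E_s$. The first is an exact transformation law.

\begin{proposition}\label{p1}
If $T=T_s(g,\tau)$ and $p,q\in B$, then
$$E_s(Tp,Tq)=\frac{E_s(p,q)}{j(g,z)\,\overline{j(g,z')}}.$$
\end{proposition}

The second is that one change of coordinates makes $E_s$ almost equal to $E_0$, uniformly up to the boundary and down to the diagonal.

\begin{proposition}\label{p2}
There are $s_1,C_1>0$ and real-analytic diffeomorphisms $\Phi_s$ of $\overline B$, $|s|\le s_1$, such that
$$e^{-C_1|s|}\le\frac{|E_0(\Phi_sp,\Phi_sq)|}{|E_s(p,q)|}\le e^{C_1|s|}\qquad\text{for all }p,q\in B .$$
Each $\Phi_s$ fixes $\{w=0\}$ pointwise and commutes with the rotations of $w$.
\end{proposition}

We then define $\rho_s$ by the diagram
\begin{equation}\label{diagram}\tag{D}
\begin{CD}
(B,E_s) @>{T_s(g,\tau)}>> (B,E_s)\\
@V{\Phi_s}VV @VV{\Phi_s}V\\
(B,E_0) @>{\rho_s(g,\tau)}>> (B,E_0).
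\end{CD}
\end{equation}
The top arrow only rescales the kernel, and the error in the vertical arrows does not depend on the group element. This gives (i) and (ii). The element $c$ acts as a rotation through the angle $2\pi s$, and a determinant argument shows that this is impossible in an isometric action.

The discrete groups in (iv) have torsion. A second, independent construction avoids it.

\begin{theorem}\label{abelian}
For each $n\ge2$ there is a uniformly quasiconformal group $\Gamma\cong\Z^2$ on $S$ that acts freely and properly discontinuously on the complement of a point, and such that no finite index subgroup of $\Gamma$ is quasiconformally conjugate to a conformal group.
\end{theorem}

Complex hyperbolic spaces were the remaining case of the following classification.

\begin{corollary}\label{classification}
Let $X$ be an irreducible symmetric space of noncompact type. Every quasi-action on $X$ is quasi-conjugate to an isometric action on $X$ if and only if $X$ is neither a real hyperbolic space of dimension at least $4$ nor a complex hyperbolic space of complex dimension at least $2$.
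\end{corollary}

Several ingredients have precedents. Rotating the fibres of a circle bundle over a surface is a known source of exotic groups on the round three-sphere; see \cite{Isa} and the survey \cite{Kap}. Comparing an invariant distance with an explicit two-point function, and reading off the distortion at infinity, is the method of Balogh and Bonk \cite{BB}, where the error is bounded, and of Capogna and Le Donne \cite{CLD}, where it is made arbitrarily small. Theorem~\ref{abelian} uses the snowflake translations of Tukia \cite{Tuk81}, and passes to a lattice as Martin did \cite{Martin}. The additional difficulty here is that the translations must preserve area exactly, in order to lift to the Heisenberg group. The non-conjugate groups in \cite{DFX} are of another kind: they live on a product of Heisenberg groups and are conformal for a different left-invariant metric.

We do not know whether the groups in Theorem~\ref{main}(iv) can be replaced by torsion-free discrete groups with the same properties.

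\section{Preliminaries}

We fix notation for the sphere and the Heisenberg group, and state the results on quasi-actions that we use. A general reference for the first two subsections is \cite{Gol}. We write $A\lesssim A'$ if $A\le CA'$ for a constant $C$, and $A\asymp A'$ if $A\lesssim A'\lesssim A$.

\subsection{Distortion on the sphere}
The distance on $B$ and the Kor\'anyi metric on $S$ are given by
\begin{equation}\label{distance}
\cosh d(p,q)=\frac{|E_0(p,q)|}{\sqrt{E_0(p,p)E_0(q,q)}},\qquad d_S(p,q)=|E_0(p,q)|^{1/2}.
\end{equation}
The metric $d_S$ is a visual metric for $(B,d)$ and is bi-Lipschitz equivalent to the Carnot--Carath\'eodory metric. A homeomorphism $f$ of $S$ is \emph{$K$-quasiconformal} if, at every $p$,
$$\limsup_{r\to0}\frac{\sup\{d_S(fp,fq): d_S(p,q)\le r\}}{\inf\{d_S(fp,fq): d_S(p,q)\ge r\}}\le K .$$
The \emph{cross ratio} of four distinct points $p,q,q',x$ is
$$\frac{d_S(p,q)\,d_S(x,q')}{d_S(p,q')\,d_S(x,q)}.$$

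\begin{lemma}\label{cross}
A homeomorphism $f$ of $S$ that changes cross ratios by a factor at most $M$ is $M$-quasiconformal.
\end{lemma}

\begin{proof}
Fix $x\neq p$. Let $q=q(r)$ and $q'=q'(r)$ realize the supremum and the infimum above. Both tend to $p$ as $r\to0$, so the factors involving $x$ cancel in the limit, before and after applying $f$. Hence
$$\frac{d_S(fp,fq)}{d_S(fp,fq')}\le (M+o(1))\frac{d_S(p,q)}{d_S(p,q')}\le M+o(1).\qedhere$$
\end{proof}

\subsection{The Heisenberg group}\label{heis}
Let $\Heis=\C^{n-1}\times\R$ with the product
$$(z,t)(z',t')=\big(z+z',\ t+t'+\tfrac12\omega(z,z')\big),$$
where $\omega=\sum dx_k\wedge dy_k$. Put $\theta=\frac12\sum(x_k\,dy_k-y_k\,dx_k)$. A Lipschitz curve $(z(\cdot),t(\cdot))$ is horizontal if $\dot t=\theta(\dot z)$, and its length is that of $z(\cdot)$. The resulting distance $d_{CC}$ is left invariant, and $d_{CC}(0,(z,t))\asymp|z|+|t|^{1/2}$.

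The Cayley transform identifies $S$ with $\Heis\cup\{\infty\}$. It takes the cross ratios of $d_S$ to those of a metric on $\Heis$ that is bi-Lipschitz equivalent to $d_{CC}$. So, by Lemma~\ref{cross}, a uniformly bi-Lipschitz group on $\Heis$ is uniformly quasiconformal on $S$. The holomorphic isometries of $B$ that fix $\infty$ act on $\Heis$ as compositions of left translations, dilations and unitary rotations of $z$.

A quasiconformal homeomorphism $f$ of $\Heis$ is quasisymmetric \cite{KR,HK}. In particular, if $d_{CC}(x,y)\asymp d_{CC}(x,y')$, then $d_{CC}(fx,fy)\asymp d_{CC}(fx,fy')$, with constants depending only on $f$ and the original ones.

\subsection{Quasi-actions}\label{quasi}
A \emph{quasi-action} of a group on a metric space $X$ assigns to each $g$ a quasi-isometry $\rho(g)$, with uniform constants, so that $\rho(gh)$ and $\rho(g)\rho(h)$ are uniformly close and $\rho(1)$ is close to the identity. It is \emph{quasi-conjugate} to an isometric action $\pi$ if there is a quasi-isometry $f$ of $X$ for which $f\rho(g)$ and $\pi(g)f$ are uniformly close.

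If $X$ is a rank one symmetric space, quasi-isometries extend to homeomorphisms of $\partial X$, and a quasi-conjugacy induces a conjugacy there. If moreover $\dim X\geq 3$, the boundary maps are quasiconformal, and every uniformly quasiconformal group on $\partial X$ is induced by a quasi-action; see \cite{BS,HK}.

The next statement is the irreducible case of the theorem on quasi-actions in \cite{KL09}. It collects results of \cite{Sul,Tuk80,Mark,Pan,KL97}.

\begin{theorem}\label{known}
Let $X$ be an irreducible symmetric space of noncompact type, other than a real hyperbolic space of dimension at least $4$ or a complex hyperbolic space of complex dimension at least $2$. Then every quasi-action on $X$ is quasi-conjugate to an isometric action on $X$.
\end{theorem}

\section{Twisted actions on the ball}

\subsection{Proof of Proposition~\ref{p1}}
Let $B'$ be the unit ball of $\C^{n-1}$. For $g\in SU(n-1,1)$ define $gz$ and $j(g,z)$ by $g(z,1)=j(g,z)(gz,1)$. The function $j(g,\cdot)$ is affine and has no zeros on $\overline{B'}$. It satisfies
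\begin{equation}\label{cocycle}
j(gh,z)=j(g,hz)\,j(h,z),\qquad 1-\langle gz,gz'\rangle=\frac{1-\langle z,z'\rangle}{j(g,z)\overline{j(g,z')}}.
\end{equation}
The pairs $(g,\tau)$, where $\tau$ is a continuous branch of $\arg j(g,\cdot)$ on $\overline{B'}$, form a group $\widetilde G$ with product $(g,\tau)(h,\sigma)=(gh,\tau\circ h+\sigma)$. This is the universal cover of $SU(n-1,1)$, and the kernel of the covering is generated by the central element $\kappa=(I,2\pi)$.

By \eqref{cocycle}, the maps \eqref{twist} compose according to this product and satisfy $1-|Tp|^2=(1-|p|^2)/|j(g,z)|^2$. Thus $T_s$ is a real-analytic action of $\widetilde G$ on $\overline B$, and
\begin{equation}\label{kappa}
T_s(\kappa)(z,w)=(z,e^{-2\pi is}w).
\end{equation}

Put $\phi(z,z')=\arg(1-\langle z,z'\rangle)$. Then
$$\phi(gz,gz')=\phi(z,z')-\tau(z)+\tau(z').$$
Indeed, by \eqref{cocycle} the two sides are continuous arguments of the same function on $B'\times B'$, and both vanish on the diagonal. So applying $T$ multiplies $e^{-is\phi}$ by $e^{is(\tau(z)-\tau(z'))}$. It multiplies $w\overline{w'}$ by
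$$\frac{e^{-is(\tau(z)-\tau(z'))}}{j(g,z)\overline{j(g,z')}}.$$
The exponentials cancel, and both terms of \eqref{kernel} are divided by $j(g,z)\overline{j(g,z')}$. \qed

\subsection{A central extension of a surface group}
Embed $SU(1,1)$ in $SU(n-1,1)$ through the last two homogeneous coordinates. Its preimage in $\widetilde G$ is the universal cover of $PSU(1,1)$. The centre of that cover is infinite cyclic, and $\kappa$ is the square of a generator.

Choose a cocompact Fuchsian group of genus two in $PSU(1,1)$, and let $a_1,b_1,a_2,b_2\in\widetilde G$ be lifts of standard generators. The Euler number of a Fuchsian representation of genus two is $\pm2$, see \cite{Gol88}. This means that
$$c:=[a_1,b_1][a_2,b_2]=\kappa^{\pm1}.$$
The subgroup generated by the four lifts is therefore a central extension of the surface group by $\langle c\rangle\cong\Z$, and it is isomorphic to $\Lambda$. We identify the two from now on. Let $\mathcal C=\{z_1=\dots=z_{n-2}=w=0\}\cap S$, a circle.

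\begin{lemma}\label{discrete}
If $s=1/N$, the action $T_s$ of $\Lambda$ on $S$ has kernel $\langle c^N\rangle$. The quotient $\Gamma_N$ is word hyperbolic and acts properly discontinuously and cocompactly on $S\setminus\mathcal C$.
\end{lemma}

\begin{proof}
An element of the kernel acts trivially on $\mathcal C$, so it has trivial image in the Fuchsian group and is a power of $c$. Now \eqref{kappa} identifies the kernel. The group $\Gamma_N$ maps onto the surface group with finite kernel, so it is word hyperbolic.

Under $T_0$ the surface group acts isometrically on $B$ and cocompactly on the complex line bounded by $\mathcal C$. It is convex cocompact with limit set $\mathcal C$, so its action on $S\setminus\mathcal C$ is properly discontinuous and cocompact. If $A\subset S\setminus \mathcal C$ is invariant under the rotations of $w$, then $T_s(g)A=T_0(g)A$ for all $g\in\Lambda$. Every compact subset of $S\setminus\mathcal C$ lies in a compact set $A$ of this kind. Hence both properties pass to $T_s$.
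\end{proof}

\section{Comparing $E_s$ and $E_0$}

In this section $|s|\le1/2$, and all implied constants are absolute. Fix $p=(z,w)$ and $q=(z',w')$ in $B$, and put
$$a=\frac1{1+s},\qquad u=w\overline{w'},\qquad \zeta=1-\langle z,z'\rangle=Re^{i\phi},\quad R>0,\ |\phi|<\frac\pi2.$$
We compare both kernels in Proposition~\ref{p2} with
$$Q=\re E_0(p,q)+i\,(\im\zeta-a\im u).$$
We shall use the identity
\begin{equation}\label{realpart}
\re Q=\re E_0(p,q)=\tfrac12\big(|p-q|^2+(1-|p|^2)+(1-|q|^2)\big)
\end{equation}
and the bound
\begin{equation}\label{Rbound}
R\ge\re\zeta\ge 1-\tfrac12(|z|^2+|z'|^2)\ge\tfrac12(|w|^2+|w'|^2)\ge|u| .
\end{equation}

\subsection{Lemmata}
The first lemma controls the terms that are quadratic in $\phi$.

\begin{lemma}\label{angle}
We have $R\phi^2\lesssim|Q|$.
\end{lemma}

\begin{proof}
By \eqref{Rbound} and \eqref{realpart}, $|w|^2\le2R$ and $|w-w'|^2\le2|Q|$. Hence
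$$|\im u|=\big|\im\big(w\,(\overline{w'}-\overline w)\big)\big|\le2\sqrt{R|Q|}.$$
Since $a\le2$, it follows that $|\im\zeta|\le|Q|+4\sqrt{R|Q|}$. Also $|\im\zeta|\le R$, and so
$$|\im\zeta|\le\min(R,|Q|)+4\sqrt{R|Q|}\le5\sqrt{R|Q|}.$$
Finally, $|\phi|\le\frac\pi2|\sin\phi|=\frac\pi2|\im\zeta|/R$.
\end{proof}

The value of $a$ is chosen so that the terms of first order in $\phi$ cancel in the next estimate.

\begin{lemma}\label{EQ}
We have $|E_s(p,q)-Q|\lesssim|s|\,|Q|$.
\end{lemma}

\begin{proof}
Write $E_0=E_0(p,q)=\zeta-u$. Since $1-a=sa$,
\begin{equation}\label{E0Q}
E_0=Q-isa\im u .
\end{equation}
Therefore, using $|u|\le R$,
\begin{align*}
E_s(p,q)-Q&=u\,(1-e^{-is\phi})-isa\im u\\
&=is\,(\phi u-a\im u)+O(s^2R\phi^2).
\end{align*}
Substituting $u=\zeta-E_0$ and $a\im u=\im\zeta-\im Q$ gives
$$\phi u-a\im u=(\phi\zeta-\im\zeta)-\phi E_0+\im Q .$$
The first term on the right has modulus $R|\phi e^{i\phi}-\sin\phi|\le2R\phi^2$. For the second, \eqref{E0Q} and $|a\im u|\le R|\phi|+|Q|$ give $|\phi E_0|\lesssim|Q|+R\phi^2$. The third is at most $|Q|$ in modulus. We conclude by Lemma~\ref{angle}.
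\end{proof}

\subsection{Proof of Proposition~\ref{p2}}
Define
$$\Phi_s(p)=\frac{(z,\sqrt a\,w)}{m(p)},\qquad m(p)=\sqrt{1+(a-1)|w|^2}.$$
This map is real-analytic near $\overline B$, and
\begin{equation}\label{height}
1-|\Phi_sp|^2=\frac{1-|p|^2}{m(p)^2}.
\end{equation}
The same formula with $1/a$ in place of $a$ gives its inverse. So $\Phi_s$ is a diffeomorphism of $\overline B$. It fixes $\{w=0\}$ pointwise and commutes with the rotations of $w$.

On the convex set $\overline B$ we have $m=1+O(|s|)$ and $\|D\Phi_s-I\|\lesssim|s|$. Hence $|\Phi_sp-\Phi_sq|=(1+O(|s|))|p-q|$. Together with \eqref{height}, this shows that each of the three nonnegative terms in \eqref{realpart} changes by a factor $1+O(|s|)$ under $\Phi_s$. Thus
$$\re E_0(\Phi_sp,\Phi_sq)=(1+O(|s|))\re Q .$$
For the imaginary part there is the exact formula
$$\im E_0(\Phi_sp,\Phi_sq)=-\frac{\im\big(\langle z,z'\rangle+au\big)}{m(p)m(q)}=\frac{\im Q}{m(p)m(q)} .$$
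It follows that $|E_0(\Phi_sp,\Phi_sq)-Q|\lesssim|s||Q|$. Since $Q\ne0$, this estimate and Lemma~\ref{EQ} prove the proposition for $s_1$ small enough. \qed

\section{A torsion-free example, after Tukia and Martin}

Put $\alpha=\log3/\log4$, so that $1<2\alpha<2$. The unbounded von Koch curve has a parametrization $\gamma:\R\to\C$ with
\begin{equation}\label{koch}
\gamma(0)=0,\qquad|\gamma(x)-\gamma(x')|\asymp|x-x'|^\alpha ,
\end{equation}
which extends to a quasiconformal homeomorphism $H$ of $\C$, see \cite{Tuk81}. We may assume that $H$ preserves orientation. We shall turn translation along $\gamma$ into a uniformly bi-Lipschitz action on $\Heis$.

\subsection{Lemmata}

\begin{lemma}\label{plane}
There is a homeomorphism $h$ of $\C$ that equals $\gamma$ on $\R$, is smooth off $\R$, and satisfies
$$|Dh(x+iy)v|\asymp|y|^{\alpha-1}|v|,\qquad\det Dh(x+iy)=|y|^{2\alpha-2}\qquad(y\ne0).$$
\end{lemma}

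\begin{proof}
We describe the construction in the upper half-plane $U$. The lower half-plane is treated in the same way.

\smallskip
\noindent{\it A smooth extension.}
Let $\varphi:U\to H(U)$ be conformal with $\varphi(\infty)=\infty$. The boundary values of $\varphi^{-1}\circ H$ are quasisymmetric. Let $F:U\to U$ be their Douady--Earle extension \cite{DE}. This extension is a quasiconformal diffeomorphism, is conformally natural, and depends continuously on the boundary values in the $C^\infty$ topology on compact sets. Normalized quasisymmetric maps with a given constant form a compact family. Rescaling by affine maps therefore gives
$$|DF\,v|\asymp\frac{\im F}{y}|v|,\qquad|D^kF|\lesssim_k\frac{\im F}{y^k}.$$
Put $h_0=\varphi\circ F$ and $\Delta=\dist(h_0(x+iy),\gamma(\R))$. By the Koebe distortion theorem, $|Dh_0v|\asymp\Delta|v|/y$ and $|D^kh_0|\lesssim_k\Delta/y^k$.

The maps on the two half-planes, together with $\gamma$, form a quasiconformal homeomorphism of $\C$. It is quasisymmetric, so $\Delta\asymp|\gamma(x+y)-\gamma(x)|\asymp y^\alpha$. Hence
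\begin{equation}\label{hzero}
|Dh_0\,v|\asymp y^{\alpha-1}|v|,\qquad|D^kh_0|\lesssim_k y^{\alpha-k}.
\end{equation}

\smallskip
\noindent{\it A divergence equation.}
Let $\mu_0=y^{2\alpha-2}$, $\mu_1=\det Dh_0$ and $f=\mu_1-\mu_0$. By \eqref{hzero}, $\mu_1\asymp\mu_0$ and $|D^kf|\lesssim_k y^{2\alpha-2-k}$. Choose $\eta\in C_c^\infty(-1,1)$ with integral one, and consider the kernel of Bogovski\u\i{} type
$$\mathcal K(x,y)=y^{-2}\eta(x/y)\,(x,y)\quad(y>0),\qquad \mathcal K(x,y)=0\quad(y\le0).$$
It is smooth off the origin and homogeneous of degree $-1$. Integration along the rays $x=\xi y$ shows that $\dv\mathcal K=\delta_0$. Put
$$Y(P)=\int_U\mathcal K(P-P')f(P')\,dP',\qquad P=(x,y)\in U .$$
Only the triangle $0<y'<y$, $|x-x'|<y-y'$ contributes. The integral converges because $2\alpha-2>-1$, and $\dv Y=f$.

To estimate $D^kY$ at height $y$, split $f$ by a smooth cutoff in $y'$ into a part supported in $y'\ge y/4$ and a part supported in $y'\le y/2$. In the first part put the derivatives on the density, and use that $|\mathcal K|$ has integral $O(y)$ over the triangle. In the second put them on $\mathcal K$, and use that $|f|$ has integral $O(y^{2\alpha})$ over the triangle. Both give
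$$|D^kY|\lesssim_k y^{2\alpha-1-k}.$$

\smallskip
\noindent{\it Correcting the Jacobian.}
We apply Moser's method \cite{Mos}. For $0\le t\le1$ let $\mu_t=\mu_0+tf\asymp\mu_0$ and $X_t=-Y/\mu_t$. Then $|X_t|\lesssim y$ and $|DX_t|\lesssim1$. So the flow $\psi_t$ of $X_t$ consists of diffeomorphisms of $U$, and
$$\im\psi_t(P)\asymp y,\qquad|\psi_t(P)-P|\lesssim y,\qquad|D\psi_t\,v|\asymp|v| .$$
In particular $\psi_1$ extends by the identity to $\R$. From $\partial_t\mu_t+\dv(\mu_tX_t)=0$ we obtain $(\mu_1\circ\psi_1)\det D\psi_1=\mu_0$. The map $h=h_0\circ\psi_1$ has the required properties.
\end{proof}

The next step uses the standard lift of a Lipschitz symplectic map to the Heisenberg group, see for instance \cite{BHT}.

\begin{lemma}\label{lift}
There is a homeomorphism $g$ of $\Heis$ that commutes with all vertical translations and whose powers $g^k$, $k\in\Z$, are uniformly bi-Lipschitz. It satisfies $g^k(0)=(z_k,t_k)$ with $z_k=(\gamma(k),0,\dots,0)$, and
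$$d_{CC}(0,g^k(0))\asymp k^\alpha\qquad(k\ge1).$$
\end{lemma}

\begin{proof}
Let $A(P)=h(h^{-1}(P)+1)$. By Lemma~\ref{plane}, off $\gamma(\R)$ the maps $A^k$ have uniformly bounded derivative and Jacobian one. By \eqref{koch} they are uniformly Lipschitz on $\gamma(\R)$. Cutting a segment at its first and last points on the closed set $\gamma(\R)$, we see that all $A^k$, $k\in\Z$, are $L$-Lipschitz on $\C$ for one $L\ge1$. The curve has Hausdorff dimension $1/\alpha<2$, so $\det DA=1$ almost everywhere.

Let $G=A\times\mathrm{id}$ on $\C\times\C^{n-2}$. The locally bounded form $G^*\theta-\theta$ is closed in the sense of distributions, so it equals $d\beta$ for a locally Lipschitz function $\beta$. By Fubini's theorem,
\begin{equation}\label{area}
\beta(\sigma(1))-\beta(\sigma(0))=\int_{G\circ\sigma}\theta-\int_\sigma\theta
\end{equation}
for almost every segment $\sigma$. Both sides are continuous under uniform convergence of curves of bounded length. So \eqref{area} holds for all segments, then for polygons, and then for all Lipschitz curves. It follows that
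$$g(z,t)=(G(z),t+\beta(z))$$
and its inverse take horizontal curves to horizontal curves. Since $g^k$ projects to $G^k$, every $g^k$ is $L$-Lipschitz for $d_{CC}$.

The formula for $z_k$ is clear, and it gives $d_{CC}(0,g^k(0))\ge|z_k|\gtrsim k^\alpha$. For the upper bound let $k,l\ge1$. The points $0$ and $(z_l,0)$ are at distance $|z_l|$. Their images under $g^k$ are $(z_k,t_k)$ and $(z_{k+l},t_{k+l}-t_l)$. Hence
$$|t_{k+l}-t_k-t_l|\lesssim|z_l|^2+|z_k||z_{k+l}|\lesssim(k+l)^{2\alpha}.$$
As $2^{2\alpha}=3$, the numbers $M_i=\max_{1\le k\le2^i}|t_k|$ satisfy $M_{i+1}\le2M_i+C3^i$. Therefore $M_i\lesssim3^i$, that is, $|t_k|\lesssim k^{2\alpha}$.
\end{proof}

Conformal maps allow only two rates of growth.

\begin{lemma}\label{growth}
Let $\psi$ be a holomorphic isometry of $B$ whose only fixed point in $S$ is $\infty$. Then there is $e\in\{\frac12,1\}$ such that $d_{CC}(x,\psi^kx)\asymp k^e$ as $k\to\infty$, for each $x\in\Heis$.
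\end{lemma}

\begin{proof}
The map $\psi$ is a similarity of $\Heis$ without fixed points, so its ratio is one. Thus $\psi(z,t)=(b,r)(Vz,t)$ with $V$ unitary. Since $\C^{n-1}=\ker(I-V)\oplus\operatorname{ran}(I-V)$, we may conjugate by a left translation so that $Vb=b$. Then $\psi^k(0)=(kb,kr)$ and $(b,r)\neq0$. Take $e=1$ if $b\ne0$, and $e=\frac12$ otherwise. Any other orbit stays at bounded distance from this one.
\end{proof}

\subsection{Proof of Theorem~\ref{abelian}}
Let $g$ be as in Lemma~\ref{lift}, let $v(z,t)=(z,t+1)$, and put $\Gamma=\langle g,v\rangle$. This is an abelian, uniformly bi-Lipschitz group on $\Heis$, so it is uniformly quasiconformal on $S$. The points $g^kv^l(0)=(z_k,t_k+l)$ leave every compact set as $(k,l)\to\infty$ in $\Z^2$. By the uniform Lipschitz bound, $\Gamma\cong\Z^2$ acts properly discontinuously on $\Heis$. Being torsion-free, it acts freely.

Suppose that a quasiconformal map $f$ of $S$ conjugates a finite index subgroup into $\Isom(B,d)$. We may assume that $f(\infty)=\infty$. For a suitable integer $M\ge1$, the maps $fg^Mf^{-1}$ and $fv^Mf^{-1}$ are holomorphic isometries fixing only $\infty$ in $S$. Let $e_1$ and $e_2$ be their exponents in Lemma~\ref{growth}. With $l=\lceil k^{2\alpha}\rceil$ we have
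$$d_{CC}(0,g^{Mk}(0))\asymp k^\alpha\asymp d_{CC}(0,v^{Ml}(0)).$$
Quasisymmetry of $f$ gives $k^{e_1}\asymp k^{2\alpha e_2}$ as $k\to\infty$. So $2\alpha=e_1/e_2\in\{\frac12,1,2\}$, which contradicts $1<2\alpha<2$. \qed

\section{The central obstruction and proof of the main result}

We first record the elementary fact that rules out isometric actions.

\begin{lemma}\label{central}
Let $c$ be a central element of a group $\Gamma$, and suppose that $c\in[\Gamma,\Gamma]$. If $\pi:\Gamma\to GL_D(\C)$ is a homomorphism and $\pi(c)$ is diagonalizable, then $\pi(c)^{D!}=I$.
\end{lemma}

\begin{proof}
Let $W$ be the eigenspace of $\pi(c)$ for an eigenvalue $\xi$. It is invariant under $\pi(\Gamma)$ because $c$ is central. The character $g\mapsto\det(\pi(g)|_W)$ is trivial on commutators, so $\xi^{\dim W}=1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
The adjoint representation embeds the full group $\Isom(B,d)$ in $GL_D(\C)$, where $D=n^2+2n$. Put $s_0=\min(s_1,1/D!)$, and define $\rho_s(g)=\Phi_sT_s(g)\Phi_s^{-1}$ as in \eqref{diagram}.

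Fix $g\in\Lambda$ and write $f=\rho_s(g)$. Define a positive continuous function $\lambda$ on $\overline B$ by $\lambda(\Phi_s(z,w))=|j(g,z)|^{-1}$. Propositions~\ref{p1} and~\ref{p2} give
\begin{equation}\label{key}
e^{-2C_1|s|}\le\frac{|E_0(fx,fy)|}{\lambda(x)\lambda(y)\,|E_0(x,y)|}\le e^{2C_1|s|}
\end{equation}
for $x,y\in B$. By continuity this also holds for distinct $x,y\in S$.

\smallskip
\noindent{\it Proof of} (i). Apply \eqref{key} to the pairs $(x,y)$, $(x,x)$ and $(y,y)$. The factors $\lambda$ cancel in \eqref{distance}, and we get
$$e^{-4C_1|s|}\le\frac{\cosh d(fx,fy)}{\cosh d(x,y)}\le e^{4C_1|s|}.$$
Since $\cosh(t+r)\ge\cosh t\cosh r$ for $t,r\ge0$, it follows that
$$\cosh\big(d(fx,fy)-d(x,y)\big)\le e^{4C_1|s|}.$$
This proves (i), because $\cosh r\ge1+r^2/2$.

\smallskip
\noindent{\it Proof of} (ii). The factors $\lambda$ also cancel in cross ratios. By \eqref{key}, $f$ changes them by a factor at most $e^{4C_1|s|}$, and Lemma~\ref{cross} gives the bound on the dilatation.

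For a smooth curve $\sigma$ in $S$ we have
$$d_S(\sigma(t),\sigma(0))^2=|t|\,|\langle\dot\sigma(0),\sigma(0)\rangle|+O(t^2).$$
So $\dot\sigma(0)$ is horizontal exactly when $d_S(\sigma(t),\sigma(0))=O(|t|)$. By \eqref{key} the diffeomorphism $f$ is bi-Lipschitz for $d_S$. Hence it preserves the horizontal distribution.

\smallskip
\noindent{\it Proof of} (iii). Since $\Phi_s$ commutes with the rotations of $w$, \eqref{kappa} gives
$$\rho_s(c)(z,w)=(z,e^{\mp2\pi is}w).$$
Suppose that a homeomorphism of $S$ conjugates $\rho_s$ to $\pi:\Lambda\to\Isom(B,d)$. The powers of $\pi(c)$ are then equicontinuous on $S$, so $\pi(c)$ is neither parabolic nor loxodromic. It fixes a point of $B$, lies in a compact subgroup, and is diagonalizable in $GL_D(\C)$. Lemma~\ref{central} gives $\pi(c)^{D!}=I$. Hence $\rho_s(c)^{D!}$ is the identity on $S$, and $sD!\in\Z$. For $|s|<s_0$ this forces $s=0$.

\smallskip
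\noindent{\it Proof of} (iv). The map $\Phi_s$ fixes $\mathcal C$ pointwise, so the assertions about the action follow from Lemma~\ref{discrete}. The image of $c$ in $\Gamma_N$ is central, is a product of commutators, and has order $N>D!$. Its image under any homomorphism to $GL_D(\C)$ has finite order and is therefore diagonalizable. By Lemma~\ref{central} no such homomorphism is injective. In particular $\Gamma_N$ does not embed in $\Isom(B,d)$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{classification}]
One implication is Theorem~\ref{known}. For real hyperbolic space of dimension $k\ge4$, Tukia \cite{Tuk81} constructed a uniformly quasiconformal group on the round $(k-1)$-sphere that is not quasiconformally conjugate to a M\"obius group. By Section~\ref{quasi} it gives a quasi-action that is not quasi-conjugate to an isometric one.

For complex hyperbolic space, take $\rho_s$ with $s\ne0$. It is a quasi-action by Theorem~\ref{main}(i), and the action it induces at infinity is its restriction to $S$. A quasi-conjugacy to an isometric action would induce a topological conjugacy on $S$, contrary to Theorem~\ref{main}(iii).
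\end{proof}

\end{document}
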